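# Short-time existence for multiphase mean curvature flow from non-regular surface clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a flat three-torus be divided into finitely many phases by a piecewise smooth surface cluster. Any number of faces may meet along an edge, at angles that vary along it, and any number of edges may meet at a vertex. We prove that every such partition is the initial datum of a classical multiphase mean curvature flow that obeys Plateau's laws for small positive times. This solves a problem recorded by Hensel and Laux and extends to three dimensions the planar theorem of Ilmanen, Neves, and Schulze. At each vertex we construct a self-similar expander with prescribed behavior along every edge. We glue these expanders and correct the result by folding the sheets at a junction onto a common domain, reflecting across the junction constraint, and matching the local solutions by an overlapping space–time Schwarz operator. As an application, quadruple points can be created at any prescribed point of a right-angled fourfold edge.

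## 1. Introduction

In Mullins's model of grain growth, a partition $\Omega_1(t),\dots,\Omega_N(t)$ evolves by

$$
\begin{cases}
V=H&\text{on each sheet},\\
\nu_{ij}+\nu_{jk}+\nu_{ki}=0&\text{where the phases }i,j,k\text{ meet}.
\end{cases}\tag{1.1}
$$

Here $\nu_{ij}$ is the unit normal pointing from phase $j$ into phase $i$, $V$ is the normal velocity, and $H=-\operatorname{div}\nu$. The second line is Herring's condition. A cluster in three dimensions is *regular* if it obeys Plateau's laws: sheets meet in threes at $120^\circ$, and triple lines meet in fours at quadruple points. Many natural initial data are not regular. Examples are typical Voronoi tessellations and the cubic grid.

In the plane, Bronsard–Reitich [3] solved (1.1) for regular triods. Ilmanen–Neves–Schulze [14] constructed regular solutions from non-regular networks by inserting the expanders of Mazzeo–Sáez [22]. Lira–Mazzeo–Pluda–Sáez [20] gave a second proof.

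For surfaces, the short-time existence theorems of Freire [10], Depner–Garcke–Kohsaka [8], and Schulze–White [23] concern initial clusters with only triple lines and with the equilibrium angles. Chodosh–Daniels-Holgate–Schulze [5] treat a single hypersurface with isolated conical points. Liao [19] studies expanders with Plateau junctions for exactly conical multiphase data. General initial data generate Brakke flows by Kim–Tonegawa [15], and Stuvard–Tonegawa [28] prove regularity of multiphase Brakke flows where they are close to a static triple junction. These results do not show that a non-regular cluster can become regular. Hensel–Laux [12, Section 1] record the construction of regular solutions from non-regular surface clusters as open, and observe that the planar gluing does not carry over directly.

This paper gives that construction. Two difficulties are absent in the plane. First, the angles vary along an edge, so one may have to change the topology of the planar expander at some of its points. Second, the expander at a vertex must match the planar expanders chosen on all adjacent edges, although these need not be minimizing.

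### Summary of results

Every piecewise smooth partition of $\mathbb T^3$ generates a regular solution (Theorem 2.3). The planar expanders along the edges can be prescribed and can be switched at finitely many points. This rests on the existence of expanders with prescribed ends (Theorem 2.4). A single initial datum can therefore have uncountably many regular evolutions (Corollary 2.6).

### Ideas of the proof

Our formulation of the conditions at a triple line follows that of X. Wang [30] for two-phase harmonic map heat flow. There the phases are folded onto one half-collar, the interface conditions become a reflection symmetry across a constraint manifold, and overlapping problems are matched by a short-time Schwarz map. The target reflection goes back to Struwe [27] and Chen–Lin [4]. Our argument has three parts.

1. *Folding, reflection, and a Schwarz operator.* The heights of three sheets form one map with boundary values in a plane $\Lambda\subset\mathbb R^3$. The linearized Herring condition is the conormal condition for $\Lambda$. This leads to estimates on the model cones. The geometry degenerates as $t\downarrow0$, so we use infinitely many overlapping patches of size proportional to $\sqrt t$. The resulting operator inverts the linearized problem for data that vanish to high order at $t=0$.

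2. *Expanders with prescribed ends.* As in Ilmanen [13], we minimize area with the weight $e^{|x|^2/4}$ in large balls. One inner variation shows that the minimizers approach the prescribed ends faster than any power of $|x|$. This is a self-similar version of the relative energy inequality of Fischer–Hensel–Laux–Simon [9], which builds on paired calibrations [17].

3. *An energy estimate with a truncated Gaussian weight.* Solutions of the linearized problem grow in $L^2$ at most like $t^{9/8}$. The gluing error corresponds to the order $t^{5/4}$, up to logarithms. Because of this gap, the vertex expanders need only be stable. They may be degenerate.

At triple junctions, related uses of folding and reflection appear in [16, 24, 8]. Jacobi fields on polyhedral cones are studied in [6]. We also use the weighted Hölder spaces of [11] and the scaling method of [25].

### Organization

Section 2 states the results. Sections 3 and 4 treat the junction constraint and the model problems. Section 5 constructs the vertex expanders, and Section 6 the approximate flow. The linearized problem is solved in Section 7 and the nonlinear problem in Section 8.

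## 2. Main results and applications

### 2.1. The initial value problem and main theorem

**Definition 2.1 (Piecewise smooth partition).** Take a smooth triangulation of a flat torus $\mathbb T^3$. This is a homeomorphism from a finite simplicial complex that is a smooth embedding on each closed simplex and whose piecewise linear differential is injective at every point. Assign a phase in $\{1,\dots,N\}$ to each tetrahedron, and call the resulting regions $\Omega_i^0$. The *faces* are the triangles that separate different phases. Their union is $\Sigma_0$. Their edges and vertices are the edges and vertices of $\Sigma_0$.

The *model cones* are the plane $\mathbf P$, the union $\mathbf Y$ of three half-planes at $120^\circ$, and the cone $\mathbf T$ over the edges of a regular tetrahedron. Their closed flat pieces are called sheets. We write $C^\alpha$ and $C^{1+\alpha}$ for the parabolic Hölder classes.

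**Definition 2.2 (Regular solution).** A family of partitions with interfaces $\Sigma_t$, $0<t\le T$, is a *regular solution* if, for some $\alpha>0$:

- near every space–time point, $\Sigma_t$ is the image of a model cone under a bi-Lipschitz map $X(\cdot,t)$, with $X\in C^{1+\alpha}$ on each closed sheet;
- each sheet separates different phases and is smooth in space and time up to the triple lines, away from the quadruple points;
- (1.1) holds pointwise.

By continuity, Herring's condition also holds at the quadruple points, so the tangent cone there is congruent to $\mathbf T$.

An *expander* is a regular cluster $\Gamma$ with $H=\frac12x\cdot\nu$. Equivalently, $\sqrt t\,\Gamma$ solves (1.1). Consider a partition of $\mathbb R^2$ by $m\ge2$ distinct rays in which adjacent sectors have different phases. A *planar expander* for it is a partition whose interface is an expander and a finite forest, with one end asymptotic to each ray and with the given phases at infinity.

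At each point $e(y)$ of an edge $e$ of $\Sigma_0$, the adjacent faces determine such a partition of the normal plane. An *edge resolution* consists of two choices:

- finitely many edge points, which are declared to be additional vertices;
- on each resulting closed edge $e$, a smooth family $\gamma_{e,y}$ of planar expanders for these partitions.

No compatibility between the families is required at any vertex.

**Theorem 2.3 (Short-time existence from non-regular clusters).** *Every piecewise smooth partition of $\mathbb T^3$ has an edge resolution. For every edge resolution there are $T>0$ and a regular solution on $(0,T]$ with the following properties.*

1. *The Hausdorff distance from $\Sigma_t$ to $\Sigma_0$ and the volumes $|\Omega_i(t)\triangle\Omega_i^0|$ are $O(\sqrt t)$. Moreover, $\mathcal H^2(\Sigma_t)\to\mathcal H^2(\Sigma_0)$, and $\Sigma_t\to\Sigma_0$ locally in $C^1$ away from the edges.*
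2. *As $t\downarrow0$, the sets $(\Sigma_t-x)/\sqrt t$ converge locally to $\gamma_{e,y}\times\mathbb R$ if $x=e(y)$ is not a vertex. If $x$ is a vertex, they converge to an expander given by Theorem 2.4.*

### 2.2. Expanders with prescribed ends

Consider a conical partition of $\mathbb R^3$ whose interface consists of finitely many planar sectors of angle at most $\pi$. The sectors meet only along boundary rays or at the origin. For each ray $e$, choose a planar expander $\gamma_e$ for the cross-section.

Let $y$ be the coordinate along $e$ and $s$ the distance to $e$. Fix a small $\kappa>0$ and a cutoff $\chi$ that equals one on $[0,1]$ and zero on $[2,\infty)$. Outside a large ball $B_{R_0}$, define a partition $E$ as follows.

- Where $s\le\kappa y$, it is $\gamma_e\times\mathbb R$.
- Where $\kappa y\le s\le2\kappa y$, the sheets of $\gamma_e\times\mathbb R$ are graphs over the sectors. Multiply their heights by $\chi(s/\kappa y)$.
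- Elsewhere, and also in $B_{R_0}$, it is the conical partition.

Write $\partial E$ for its interface, and $O(r^{-\infty})$ for decay faster than every power of $r=|x|$.

**Theorem 2.4 (Expanders with prescribed ends).** *There is a partition of $\mathbb R^3$ that locally minimizes area with the weight $w=e^{|x|^2/4}$ and whose interface $\Gamma$ is an expander with finitely many quadruple points. Outside a compact set, $\Gamma=(\mathrm{id}+W)(\partial E)$ with the same phases. Here $W$ is continuous, and $W$ and all its derivatives are $O(r^{-\infty})$ on each closed sheet.*

**Remark 2.5 (Scope).** All surface tensions and mobilities are equal. Compact clusters in $\mathbb R^3$ are covered by placing them in a large torus. We do not claim that a flow has piecewise smooth shape at a later singular time.

### 2.3. Application to the creation of quadruple points

**Corollary 2.6.** *Suppose that exactly four faces meet at right angles along an edge $e$ and separate four distinct phases. For every interior point $p$ of $e$ there is a regular solution in which a quadruple point emerges from $p$ and from no other interior point of $e$.*

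*Proof.* Number the phases cyclically. The proof of Lemma 3.2 gives a tree expander for the cross. Its junctions have types $123$ and $134$, say. Rotating the tree by $90^\circ$ while keeping the labels of the sectors gives types $124$ and $234$.

Make $p$ the only additional vertex on $e$, and use one tree on each side of it. The expander at $p$ has exactly one unbounded end of a triple line of type $123$. That line must terminate at a quadruple point. The solution constructed in Section 8 has only the quadruple points inherited from the vertex expanders. ∎

### Notation guide

- $J$: the union of the closed triple lines.
- $a=1,2,3$: the sheets $ij,jk,ki$ at a triple line, with normals $\nu_a$ and inward unit conormals $n_a$.
- $A=-D\nu$: the second fundamental form; $k_a=A(n_a,n_a)$.
- $D_t$: the normal time derivative; $x^\top$: the tangential part of $x$.
- $Q_r=B_r\times(-r^2,0]$.
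- $\alpha\in(0,\frac12)$: a fixed exponent, no larger than those in (F2) and (F3) of Section 5.

## 3. Geometry of the junction constraint

*Convention on constants.* Constants may depend on the initial partition and on the chosen expanders. They do not depend on $t$ or $T$.

### 3.1. Linearization and stability

Consider a moving cluster that satisfies Herring's condition. A family of functions $u_{ij}=-u_{ji}$ on its sheets is *admissible* if

$$
(u_1,u_2,u_3)\in\Lambda:=\{u_1+u_2+u_3=0\}\quad\text{on }J.
$$

If $W$ is a continuous vector field, then $u=W\cdot\nu$ is admissible. The part of $W$ normal to a triple line is $\frac23\sum_c u_c\nu_c$. Hence $W\cdot n_a=\mu_a(u):=\frac23\sum_cu_c\,\nu_c\cdot n_a$.

Define

$$
\mathcal Ju=D_tu-\Delta u-|A|^2u,\qquad
\mathcal Ku=-\sum_a\bigl(\partial_{n_a}u_a+k_a\mu_a(u)\bigr)n_a .
$$

The first variations under the displacement $W$ are

$$
\delta(V-H)=\mathcal Ju+W^\top\!\cdot\nabla(V-H),\qquad \delta\sum_a\nu_a=\mathcal Ku.\tag{3.1}
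$$

The first formula is standard. For the second, use $\delta\nu_a=-\nabla u_a-AW^\top$. The component of $W$ along the line differentiates $\sum\nu_a=0$ and contributes nothing. The total variation is normal to the line, so only the $n_a$-components remain.

Set $q(u)=-\sum_a k_a\mu_a(u)u_a$. Since $n_a\cdot n_c=-\frac12$ for $a\ne c$, every admissible $u$ satisfies

$$
\sum_au_a\partial_{n_a}u_a=q(u)-\frac23\sum_a(\mathcal Ku\cdot n_a)u_a.\tag{3.2}
$$

Let $\mathsf v$ be the velocity of the triple lines. For admissible $z$, put

$$
\mathcal Q(z)=\int|\nabla z|^2+\bigl(\tfrac12HV-|A|^2\bigr)z^2+\int_J\Bigl(q(z)+\frac12\sum_a(\mathsf v\cdot n_a)z_a^2\Bigr).
$$

Near a quadruple point $p$, the expanders used below satisfy

$$
|A|\le C|x-p|^{\alpha-1}.\tag{3.3}
$$

Then $|A|^2$ on the sheets and $|A|$ on $J$ are locally integrable to a power greater than one. By the two-dimensional Sobolev and trace inequalities, the lower-order terms of $\mathcal Q$ are locally bounded by $\eta\|\nabla z\|_2^2+C_\eta\|z\|_2^2$ for every $\eta>0$.

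**Lemma 3.1 (Stability inequality).** *Let $\Gamma$ be an expander of dimension $n\in\{1,2\}$ that satisfies (3.3). Suppose that the second variation of $\int_\Gamma w$ is nonnegative. Then, for the flow $\sqrt t\,\Gamma$ at $t=1$ and every compactly supported admissible $z\in H^1$,*

$$
\mathcal Q(z)+\frac1{16}\int|x^\top|^2z^2\ge-\frac{n+2}4\int z^2.\tag{3.4}
$$

*Proof.* Points have zero capacity in dimension two. We may therefore assume that $z$ is smooth on each sheet and vanishes near the quadruple points. Then $u=w^{-1/2}z$ is the normal part of a compactly supported, sheetwise smooth Lipschitz field $W$.

The first variation of weighted area is

$$
\int w\bigl(\tfrac12x\cdot\nu-H\bigr)u-\int_Jw\,W\cdot\sum_a n_a .
$$

The $n_a$ are obtained from the $\nu_a$ by a common right-angle rotation. Differentiating once more and using (3.1) therefore gives

$$
0\le\int w\Bigl(|\nabla u|^2+\bigl(\tfrac12-|A|^2\bigr)u^2\Bigr)+\int_Jw\,q(u).
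$$

Now $w|\nabla u|^2=|\nabla z|^2+\frac1{16}|x^\top|^2z^2-\frac14x^\top\!\cdot\nabla z^2$. Integrate the last term by parts, using $\operatorname{div}x^\top=n+2H^2$, $V=H$, and $\mathsf v=x/2$. This gives (3.4). ∎

### 3.2. Planar expanders

Curves with $H=\frac12x\cdot\nu$ are the geodesics of the complete metric $g=w^2|dx|^2$ on $\mathbb R^2$. Its curvature is $-w^{-2}<0$.

Differentiating the equation shows that $H=ce^{-|x|^2/4}$ along each such curve. In Euclidean arclength we also have $(|x|^2)''=2+4H^2\ge2$. Thus the tangent converges at each end, and $x\cdot\nu\to0$. Each end is therefore a graph $\phi(s)$ over a ray from the origin, with $\phi=O(s^{-2}e^{-s^2/4})$.

The curve solves $x'=(\cos\theta,\sin\theta)$, $\theta'=ce^{-|x|^2/4}$. Differentiating this system shows that the limiting ray depends smoothly on the initial point and direction. It also shows that all derivatives of $\phi$, including those in these parameters, are $O(s^Ce^{-s^2/4})$.

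We use the following theorem of Mazzeo–Sáez [22]. Any two distinct rays are the asymptotes of a $g$-geodesic. Any $m\ge3$ distinct rays are the asymptotes of an embedded tree of $g$-geodesics with triple junctions at $120^\circ$.

**Lemma 3.2 (Existence and persistence).** *Every conical partition of the plane has a planar expander. Every planar expander has nonnegative second variation and extends to a smooth family when the rays are slightly moved. In particular, edge resolutions exist.*

*Proof.* If all sectors have distinct phases, use [22]. Otherwise, two nonadjacent sectors have the same phase. They split the rays into two consecutive groups, each of which defines a conical partition with fewer rays. By induction, each group has an expander.

That expander lies in the $g$-half-plane bounded by the geodesic joining the extreme rays of its group. Indeed, the $g$-distance to this half-plane is convex and tends to zero along all ends. By convexity and Herring's condition, a positive maximum would propagate to a whole component. The two half-planes are disjoint, since their boundary geodesics have unlinked ends. The union of the two expanders is the required one.

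The second variation of $g$-length is $\sum\int(\mathsf j'^2+w^{-2}\mathsf j^2)\ge0$. Here $\mathsf j$ is the normal component of the variation, and lengths and derivatives refer to $g$.

For persistence, take as unknowns the junction positions and the initial directions of the unbounded branches. For a component without junctions, take the two parameters of the geodesic. Herring's condition and the prescribed rays give as many equations as unknowns.

An element of the kernel of the linearization gives Jacobi fields $\mathsf j''=w^{-2}\mathsf j$. At each junction they have sum zero and equal derivatives. On each end, $|\mathsf j|$ is convex and $O(s^C)$, which is sublinear in $g$-arclength. Hence $|\mathsf j|$ is nonincreasing there. Integration by parts gives $\sum\int(\mathsf j'^2+w^{-2}\mathsf j^2)\le0$, so the kernel is trivial. The implicit function theorem gives the family.

Finally, cover each edge of $\Sigma_0$ by finitely many intervals that carry such families, and subdivide. ∎

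## 4. Reflection and the model problems

### 4.1. Function spaces

On a model cone set $\rho=\min\{1,\operatorname{dist}(\cdot,J)\}$. Sheet by sheet, define

$$
\|f\|_{\mathcal F}=\sup_{(x,t)}\rho^{1-\alpha}\bigl(|f(x,t)|+\rho^\alpha[f]_{\alpha;Q_{\rho/2}(x,t)}\bigr),
$$

$$
\|W\|_{\mathcal X}=\|W\|_{C^{1+\alpha}}+\|\partial_tW\|_{\mathcal F}+\|\nabla^2W\|_{\mathcal F}.
$$

Vector fields in $\mathcal X$ are continuous across $J$. Scalar families in $\mathcal X$ are admissible.

At a quadruple point, order the four triples of phases as the faces of an oriented tetrahedron. The four vectors $\sum_a\nu_a$ then add up to zero for any cluster, because each sheet occurs twice with opposite orientations. Accordingly, let $\mathcal G$ be the space of $C^\alpha$ fields $b$ along the closed triple lines that are normal to these lines and whose four values at each quadruple point add up to zero. Put $\mathcal Y=\mathcal F\times\mathcal G$.

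The model problem is $\partial_tu-\Delta u=f$, $\mathcal Ku=b$, for admissible $u$. Its weak form is

$$
\int\partial_tu\,\phi+\nabla u\cdot\nabla\phi=\int f\phi+\frac23\int_J\sum_a(b\cdot n_a)\phi_a\tag{4.1}
$$

for all admissible $\phi\in H^1$. The right-hand side is meaningful, because integration transverse to $J$ gives

$$
\int_{B_1(x)}\rho^{\alpha-1}|\phi|+\int_{J\cap B_1(x)}|\phi|\le C\|\phi\|_{H^1(B_2(x))}.\tag{4.2}
$$

### 4.2. A Liouville theorem

Write $|u|_r=(r^{-4}\iint_{Q_r}u^2)^{1/2}$, with integration over the cone.

**Lemma 4.1.** *Let $u$ be an ancient weak solution on $\mathbf Y$ or $\mathbf T$ with $f=b=0$. Suppose that $|u|_R\le CR^{1+\alpha}$ for $R\ge1$. Then $u$ is independent of time and affine on each sheet.*

*Proof.* On $\mathbf Y$, fold the three sheets onto one half-plane $\{(y,s):s\ge0\}$, and set $\mathbf u=(u_1,u_2,u_3)$. The junction conditions become

$$
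\mathbf u\in\Lambda,\qquad\partial_s\mathbf u\perp\Lambda\qquad\text{at }s=0.
$$

Let $\mathcal R_\Lambda$ be the orthogonal reflection across $\Lambda$. The extension $\mathbf u(y,-s,t)=\mathcal R_\Lambda\mathbf u(y,s,t)$ solves the heat equation on the whole plane. By its growth, it is affine.

On $\mathbf T$, we first find the homogeneous static solutions $r^\lambda\phi$ with $\lambda\geq 0$. The link is the complete graph on four nodes, with arcs of length $\theta_*=\arccos(-1/3)$. The function $\phi$ is an eigenfunction of the Dirichlet form on admissible functions, with $\phi''=-\lambda^2\phi$.

At a point $\omega$ of the arc $ij$, let $\psi$ be the derivative of $\phi_{ij}$ in the direction $\omega\times\nu_{ij}$. The conormal condition makes $\psi$ continuous at the nodes. Admissibility makes its outgoing derivatives add up to zero. If $0<\lambda<\pi/\theta_*$, then $\psi$ is determined by its node values, and

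$$
\sum_{p'\ne p}\psi(p')=3\cos(\lambda\theta_*)\,\psi(p)
$$

at each node $p$. The adjacency matrix has eigenvalues $3$ and $-1$, which forces $\lambda=1$.

Now expand a static $H^1_{\rm loc}$ solution in eigenfunctions of the link. The modes $r^{-\lambda}$ and $\log r$ have infinite energy and do not occur. Since $\pi/\theta_*>3/2$, a static solution with growth $R^{1+\alpha}$ contains only the degrees $0$ and $1$. It is affine on each sheet, and it vanishes if $|u|_R\to0$.

For general $u$, mollify in time and test (4.1) with $\zeta^2u$ and $\zeta^2\partial_tu$, where $\zeta$ is a cutoff. This gives $|\partial_tu|_R\le CR^{-2}|u|_{4R}$. By iteration, $u$ is a polynomial in $t$. If its degree were $m\ge1$, then $\partial_t^mu$ would be a nonzero static solution with $|\partial_t^mu|_R\to0$. Hence $u$ is static. ∎

### 4.3. Solvability on the model cones

**Proposition 4.2.** *Let $0<t_1\le5$. Let $(f,b)\in\mathcal Y$ be given on a model cone for $t\le t_1$, have bounded support, and vanish for $t\le0$. The finite-energy solution $u$ of (4.1) that vanishes for $t\le0$ is classical. There is a vector field $W$ with $W\cdot\nu=u$ and*

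$$
\|u\|_{\mathcal X}+\|W\|_{\mathcal X}\le C\|(f,b)\|_{\mathcal Y},
$$

*where $C$ depends only on $\alpha$. The map $(f,b)\mapsto W$ is linear and causal: $W$ up to a given time depends only on the data up to that time.*

*Proof.* The case of $\mathbf P$ is classical. Normalize the data to have norm one. By (4.2), Galerkin's method gives a unique weak solution. Testing with $e^{-|x-x_0|}u$ bounds its $L^2$ norm on all unit cylinders uniformly.

*Step 1: constant junction data.* For a symmetric matrix $S$, the function $p=\nu\cdot Sx$ is admissible, and $\mathcal Kp=\sum_a(\nu_a\cdot S\nu_a)\nu_a$. On $\mathbf T$, the six numbers $\nu\cdot S\nu$ can be prescribed freely, because the normals are the edges of a tetrahedron. We have $\mathcal Kp=0$ exactly when these numbers are equal. The range therefore has dimension five. The constant data in $\mathcal G$ have dimension $8-3=5$, so all of them are attained. On $\mathbf Y$, the same count gives dimension two.

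*Step 2: expansion at the origin.* Let $u$ solve (4.1) in $Q_1$, with

$$
|u|_1\le1,\qquad |f|\le\operatorname{dist}(\cdot,J)^{\alpha-1},\qquad\|b\|_{C^\alpha}\le1.
$$

We claim that there is an admissible sheetwise affine $p$, with bounded coefficients and $\mathcal Kp=b(0,0)$, such that

$$
|u-p|_r\le Cr^{1+\alpha}\qquad(0<r\le1).\tag{4.3}
$$

By Step 1 we may assume that $b(0,0)=0$. Let $\mathcal P$ be the space of sheetwise affine static solutions with zero data. Put

$$
\Theta(r)=r^{-1-\alpha}\min_{p\in\mathcal P}|u-p|_r.
$$

It suffices to bound $\Theta$, since the minimizers at dyadic radii then converge to the required $p$.

If there is no uniform bound, choose solutions $u_m$ and radii $r_m$ with $\Theta_m(r_m)\ge m$ and $\Theta_m(r)\le\Theta_m(r_m)$ for $r_m\le r\le1$. Necessarily $r_m\to0$. Let $p_m$ be the minimizer at $r_m$, and set

$$
v_m(x,t)=\frac{(u_m-p_m)(r_mx,r_m^2t)}{r_m^{1+\alpha}\Theta_m(r_m)}.
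$$

Then $|v_m|_1=1$, and $v_m\perp\mathcal P$ in $L^2(Q_1)$. Summing the differences of minimizers at consecutive dyadic radii gives $|v_m|_R\le CR^{1+\alpha}$ for $1\le R\le1/r_m$.

By (4.2), the right-hand sides of the equations for $v_m$ tend to zero locally in the dual of $L^2H^1$. Caccioppoli's inequality and the Aubin–Lions lemma give a subsequence that converges in $L^2_{\rm loc}$. By Lemma 4.1 the limit lies in $\mathcal P$. It also has norm one and is orthogonal to $\mathcal P$, which is impossible.

*Step 3: the estimate for $u$.* On $\mathbf T$, apply (4.3) at the vertex. At a nearby point $x'\in J\setminus\{0\}$, apply the version for $\mathbf Y$ to $u-p$ on the cylinder of radius $c|x'|$. This is legitimate because the junction datum of $u-p$ is $O(|x'|^\alpha)$ there.

It follows that on every cylinder $Q_{3\rho/4}(x,t)$ in a sheet, $u$ differs from an affine function by $O(\rho^{1+\alpha})$ in mean square. Interior Schauder estimates bound $u$ in $L^\infty$ and bound $\partial_tu$ and $\nabla^2u$ in $\mathcal F$. Integrating the bounds $C\rho^{\alpha-1}$ along segments that leave the boundary gives the $C^{1+\alpha}$ bound. Integration by parts in (4.1) then gives $\mathcal Ku=b$.

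*Step 4: the vector field.* On $\mathbf T$, let $\tau_e$ be the directions of the four triple lines and $P_e=I-\tau_e\otimes\tau_e$. Then $\sum_eP_e=\frac83I$. Fold the four lines onto $s\ge0$, and set

$$
U_e(s,t)=\frac23\sum_au_a(s\tau_e,t)\nu_a,\qquad
W_e=U_e+\frac38\Bigl(\tau_e\cdot\sum_{e'}U_{e'}\Bigr)\tau_e.
$$

By admissibility, $u_{ij}(0,t)=\nu_{ij}\cdot c(t)$ for a unique vector $c(t)$. Hence $U_e(0,t)=P_ec(t)$ and $W_e(0,t)=c(t)$.

On the sheet spanned by $\tau_e$ and $\tau_{e'}$, put

$$
\widetilde W(s\tau_e+s'\tau_{e'},t)=W_e(s,t)+W_{e'}(s',t)-c(t).
$$

This field is $C^{1+\alpha}$ and has the boundary values $W_e$ and $W_{e'}$.

Regularize it in Whitney's manner. Where $\rho\approx2^{-m}$, convolve at a parabolic scale proportional to $2^{-m}$, with a kernel that is even in space and supported in the past. Then sum with a partition of unity. The result $\widehat W$ has the same boundary values, and $\|\widehat W\|_{\mathcal X}\le C\|\widetilde W\|_{C^{1+\alpha}}$. Take $W=u\nu+\widehat W^\top$.

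On $\mathbf Y$, do the same with $\widetilde W(y,s,t)=\frac23\sum_au_a(y,0,t)\nu_a$. ∎

### 4.4. Smoothness up to a triple line

Let $\tau$ be the direction of the axis of $\mathbf Y$. A *folded height* $\mathbf u(y,s,t)\in\mathbb R^3$, with $\mathbf u\in\Lambda$ at $s=0$, describes the three sheets

$$
X_a=y\tau+\bigl(s+\mu_a(\mathbf u)\bigr)n_a+u_a\nu_a .
$$

**Lemma 4.3.** *Suppose that a solution of (1.1) with smooth open sheets is, in $Q_2$, the image of $\mathbf Y$ under a continuous map that is $\epsilon$-close to the identity in $C^{1+\alpha}$ on each sheet. If $\epsilon$ is small, then in $Q_1$ it has a folded height with $\|\mathbf u\|_{C^k}\le C_k\epsilon$ for all $k$.*

*Proof.* Extend each sheet to a $C^{1+\alpha}$ graph over its plane. The three conditions that $X_a$ lie on the $a$-th graph determine $\mathbf u$ by the implicit function theorem. At $s=0$, the point of the triple line provides a solution in $\Lambda$, and by uniqueness it is this solution. Interior estimates for the graphs give $\|\mathbf u\|_{\mathcal X}\le C\epsilon$ locally.

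The equations become

$$
\partial_t\mathbf u=\mathsf A(\nabla\mathbf u)\nabla^2\mathbf u\quad(s>0),\qquad
\mathbf u\in\Lambda,\quad\mathsf B(\nabla\mathbf u)=0\quad(s=0).
$$

Here $\mathsf A$ and $\mathsf B$ are smooth, $\mathsf A(0)\nabla^2=\Delta$, and $D\mathsf B(0)\nabla=\mathcal K$.

Let $\mathbf w$ be the difference of $\mathbf u$ and a translate of $\mathbf u$ in $y$ or $t$. It solves the model problem with $f=\mathsf a\nabla^2\mathbf w+\mathsf c\nabla\mathbf w$ and $b=\mathsf b\nabla\mathbf w$. The coefficients $\mathsf a,\mathsf b$ are $O(\epsilon)$ in $C^\alpha$, and $\mathsf c$ is $O(\epsilon)$ in $\mathcal F$. Applying Proposition 4.2 to cutoffs of $\mathbf w$ and interpolating gives

$$
\|\mathbf w\|_{\mathcal X(Q_r)}\le\tfrac12\|\mathbf w\|_{\mathcal X(Q_{r'})}+C(r'-r)^{-C}\sup|\mathbf w|\qquad(r<r').
$$

The usual iteration over the radii removes the first term on the right.

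Translations in $y$ now give $\partial_y\mathbf u\in C^{1+\alpha}$. A time translation by $h$ gives $\|\mathbf w\|_{\mathcal X}\le C\epsilon h^{(1+\alpha)/2}$. Thus second differences in time are $O(\epsilon h^{1+\alpha})$, and $\mathbf u$ is Lipschitz in time. Repeating the estimate gives $\partial_t\mathbf u\in C^{1+\alpha}$. The equation then gives $\partial_{ss}\mathbf u\in C^\alpha$.

The system is a small perturbation of a Neumann problem for the $\Lambda$-component and a Dirichlet problem for the $\Lambda^\perp$-component. Classical Schauder theory [26] gives the higher estimates. ∎

## 5. Construction of the vertex expanders

For a partition $F$ into $N$ sets of locally finite perimeter, let $F_{ij}=\partial^*F_i\cap\partial^*F_j$ and $\mathcal A(F)=\sum_{i<j}\int_{F_{ij}}w$. The interface $\Gamma$ of a local minimizer is the support of its area measure. We use three known facts.

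**(F1)** Local minimizers for weights that converge locally uniformly to a positive limit subconverge in $L^1_{\rm loc}$ to a local minimizer. Their interfaces converge as varifolds (see [21, 18]). A local minimizer of $\mathcal A$ has $|H|\le|x|/2$. By monotonicity, $\mathcal H^2(\Gamma\cap B_s(x))\ge cs^2$ for $x\in\Gamma$ and $s\le(1+|x|)^{-1}$.

**(F2)** The set $\Gamma$ is locally almost minimal in Almgren's sense, with a linear gauge [2, 18]. By Taylor's theorem [29, 7], near each point it is the image of a model cone under a $C^{1,\alpha}$ diffeomorphism whose differential at that point is an isometry.

**(F3)** Suppose that integral varifolds with $\|H\|_\infty\to0$ converge in $B_1$ to $\mathbf P$ or $\mathbf Y$ with multiplicity one. Then in $B_{1/2}$ they are eventually images of that cone under maps that converge to the identity in $C^{1,\alpha}$ on each sheet [1, 24, 6].

### 5.1. A calibration for the ends

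Let $E$ be the partition of Section 2.2. By the Gaussian decay in Section 3.2,

$$
\tfrac12x\cdot\nu-H=O(r^{-\infty})\quad\text{on }\partial E.
$$

Put $d_{ij}=\min\{1,\operatorname{dist}(\cdot,E_{ij})\}$, with $d_{ij}=1$ if $E_{ij}$ is empty.

**Lemma 5.1.** *Outside a large ball there are vector fields $\xi_1,\dots,\xi_N$ and a smooth vector field $Z$ with the following properties, where $\xi_{ij}=\xi_i-\xi_j$.*

1. *$\xi_{ij}=\nu_{ij}$ on $E_{ij}$, and $|\xi_{ij}|\le1-cd_{ij}^2$.*
2. *$Z$ is tangent to the sheets and triple lines of $\partial E$.*
3. *$\xi_i$, $x\cdot\xi_i$, $\partial_Z\xi_i$, and $Z-x$ are bounded in $C^{1,1}$.*

*Proof.* Property 1 is preserved by convex combinations, so we construct the $\xi_i$ locally. Fields that are not mentioned are zero.

Consider a junction $p$ of $\gamma_e$, with arcs $\gamma_a$. The functions $l_a=1-\operatorname{dist}(\cdot,\gamma_a)^2$ are $C^{1,1}$ near $p$. A triangle with side lengths $l_a$ has side vectors

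$$
l_a\bigl(\cos(\vartheta+\beta_a),\sin(\vartheta+\beta_a)\bigr).
$$

Here $\vartheta$ is free, and $\beta_a\in C^{1,1}$ differs from the angle of $\nu_a(p)$ by $O(|x-p|^2)$. We need $\vartheta+\beta_a$ to be the angle of $\nu_a$ along $\gamma_a$.

This prescribes $\vartheta$ on the three arcs. Its derivatives at $p$ are, up to a common sign, the curvatures $H_a$. They satisfy $\sum H_a=\frac12p\cdot\sum\nu_a=0$, so they are the derivatives of one linear function. The remainders vanish to first order at $p$. Extend them with cutoffs that are homogeneous of degree zero. This gives $\vartheta\in C^{1,1}$. Let $\xi_i,\xi_j,\xi_k$ be the vertices of the triangle relative to its centroid.

Near an open arc or sheet between phases $i$ and $j$, choose a defining function $h$ that is positive in phase $i$. Set $\xi_i=-\xi_j=\frac12\beta(h)\nabla h/|\nabla h|$. The cutoff $\beta\ge0$ equals $1-h^2$ near zero, is less than one elsewhere, and has small support.

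In a large fixed tube $s\le s_0$ around each ray, patch these fields in the cross-section and extend them independently of $y$. Outside the tubes, each sheet is a graph $x_3=\phi(x_1,x_2)$ over a sector, and we use $h=x_3-\phi$. All derivatives of $\phi$ and of $x\cdot\nabla\phi$ are bounded.

In the tubes take $Z=y\,\partial_y$, so that $\partial_Z\xi_i=0$ there. Outside them take

$$
Z=x-\chi(|h|)\,(\phi-x\cdot\nabla\phi)\,e_3
$$

near each sheet, and $Z=x$ elsewhere. Interpolate on $s_0\le s\le s_0+1$ with a function of $s$. Both choices of $Z$ are tangent to $\partial E$. The identity $x\cdot\nabla h=h+\phi-x\cdot\nabla\phi$ gives property 3. ∎

With $\xi=\xi_{ij}$ and $d=d_{ij}$, it follows that

$$
\begin{gathered}
|\operatorname{div}\xi+\tfrac12x\cdot\xi|\le Cd+O(r^{-\infty}),\qquad|Z\cdot\xi|\le Cd,\\
|\xi\cdot\partial_Z\xi|\le Cd^2,\qquad\partial_Z\xi+DZ^{\mathsf T}\xi=c(x)\,\xi+O(d),
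\end{gathered}\tag{5.1}
$$

where $c(x)$ is bounded. To see this, note that $|\xi|^2-1$ vanishes to first order on $E_{ij}$. Hence $\operatorname{div}\xi=-H$ there. Since $Z$ is tangent, $\partial_Z|\xi|^2$ also vanishes to first order on $E_{ij}$. The vector $\partial_Z\xi+DZ^{\mathsf T}\xi$ is normal along $E_{ij}$ by the symmetry of $A$. Property 3 extends these statements off $E_{ij}$.

### 5.2. Confinement of minimizers

Let $F^R$ minimize $\mathcal A$ in $\overline B_R$ among the partitions that equal $E$ outside $B_R$. Filling a ball with one phase shows that its area in any fixed ball is bounded uniformly in $R$. Put $d_i=\min\{1,\operatorname{dist}(\cdot,E_i)\}$.

**Proposition 5.2.** *For every large $K$ there is $C_K$ such that, for all large $R$,*

$$
\sum_i\int_{F_i^R}r^Kd_i\,dx\le C_K.\tag{5.2}
$$

*Proof.* Write $F=F^R$. Choose $R_K\ge2\sqrt K$ so large that (5.1) and $x\cdot Z\ge r^2/2$ hold for $r\ge R_K-1$. Let $\psi\ge0$ be smooth, compactly supported in $\{r>R_K-1\}$, and equal to $r^K$ for $R_K\le r\le R+1$. On $B_{R_K}$, choose it independently of $R$. Put $G=\psi w^{-1}Z$.

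The forward flow of $-G$ preserves $E$ and maps $\overline B_R$ into itself. It therefore produces competitors, and $\delta\mathcal A(F)[G]\le0$.

On $F_{ij}$ write $\nu=\nu_{ij}$, $\xi=\xi_{ij}$, and $\mathfrak e=1-\xi\cdot\nu$. Since $2\mathfrak e=|\nu-\xi|^2+1-|\xi|^2$,

$$
|\nu-\xi|^2+d_{ij}^2+|(\nu-\xi)\cdot\xi|\le C\mathfrak e.\tag{5.3}
$$

The first variation has the integrand $\operatorname{div}(wG)-w\,\nu\cdot DG\,\nu$. The divergence theorem on each phase gives $\sum_{i<j}\int_{F_{ij}}\nu\cdot\operatorname{curl}(w\xi\times G)=0$. Subtracting this identity yields

$$
\delta\mathcal A(F)[G]=\sum_{i<j}\int_{F_{ij}}\mathfrak e\operatorname{div}(wG)-w\,\nu\cdot\bigl(\partial_G\xi+DG(\nu-\xi)\bigr)+\operatorname{div}(w\xi)\,G\cdot\nu .
$$

The integrand vanishes for $r>R$, where $F=E$. The region $r\le R_K$ contributes at most $C_K$ in absolute value. In between, the integrand is $r^K$ times

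$$
\begin{aligned}
&\mathfrak e\Bigl(K\frac{x\cdot Z}{r^2}+\operatorname{div}Z\Bigr)-\nu\cdot\bigl(\partial_Z\xi+DZ(\nu-\xi)\bigr)\\
&\quad+\Bigl(\frac12-\frac K{r^2}\Bigr)(Z\cdot\nu)\,x\cdot(\nu-\xi)+\bigl(\operatorname{div}\xi+\tfrac12x\cdot\xi\bigr)Z\cdot\nu .
\end{aligned}
$$

The second term equals

$$
-\xi\cdot\partial_Z\xi-(\nu-\xi)\cdot(\partial_Z\xi+DZ^{\mathsf T}\xi)+O(|\nu-\xi|^2),
$$

which is $O(\mathfrak e)$ by (5.1) and (5.3). The same bounds give $x\cdot(\nu-\xi)=Z\cdot\nu+O(\sqrt{\mathfrak e})$. By Young's inequality, the whole expression is at least

$$
(K/2-C)\,\mathfrak e+\tfrac18(Z\cdot\nu)^2-O(r^{-\infty}),
$$

with $C$ independent of $K$. For large $K$ we conclude that

$$
\sum_{i<j}\int_{F_{ij}}\psi\bigl(d_{ij}^2+(Z\cdot\nu)^2\bigr)\le C_K.\tag{5.4}
$$

The field $Z$ is Lipschitz and its flow preserves $E_i$, so $|\partial_Zd_i|\le Cd_i$. Hence $\operatorname{div}(\psi d_iZ)\ge r^Kd_i$ for $R_K\le r\le R$. Integrate $\operatorname{div}(\psi d_iZ)$ over $F_i$. Since $d_i\le d_{ij}$, the boundary term is bounded by (5.4). This proves (5.2). ∎

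*Proof of Theorem 2.4.* By (F1), a subsequence of the $F^R$ converges to a local minimizer $F$. It satisfies (5.2) for all $K$. Hence

$$
|(F_i\triangle E_i)\cap B_1(x)|=O(r^{-\infty}).\tag{5.5}
$$

Suppose that points $x\in\Gamma$ with $r\to\infty$ had distance at least $r^{-k}$ from $\partial E$, for some $k\ge2$. After rescaling by $r^{-k}$, (5.5) would give convergence to a single phase. This contradicts the density bound in (F1). Thus $F=E$ outside an $O(r^{-\infty})$-neighborhood of $\partial E$.

Next rescale by $r^{-2}$ about a distant point of a triple line of $E$. By (5.5) and (F1), the rescaled interfaces converge to $\mathbf Y$, and their mean curvatures tend to zero. Apply (F3), and then Lemma 4.3 to the flow $\sqrt t\,\Gamma$. The folded heights of $\Gamma$ and $\partial E$ are bounded in every $C^k$ at this scale, and they differ by $O(r^{-\infty})$ in $C^0$. By interpolation they differ by $O(r^{-\infty})$ in every $C^k$. The same argument with $\mathbf P$ applies at distance at least $cr^{-2}$ from the triple lines.

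To obtain $W$, first move the triple lines of $E$ onto those of $\Gamma$ within their normal planes. Then write each sheet of $\Gamma$ as a normal graph over the moved sheet.

By (F2) and Lemma 4.3, $\Gamma$ is regular, and its quadruple points are isolated. They lie in a compact set, so there are finitely many. ∎

These expanders satisfy (3.3). Indeed, at distance $s$ from a quadruple point, (F2) shows that the flow rescaled by $cs$ is $O(s^\alpha)$-close to $\mathbf Y$ or $\mathbf P$. Lemma 4.3 and interior estimates then give $s|A|\le Cs^\alpha$. Since they are minimizers, Lemma 3.1 applies to them.

## 6. The approximate flow

Fix an edge resolution. At each vertex $v$, apply Theorem 2.4 to the tangent cone of $\Sigma_0$ and the endpoint values of the adjacent families. Call the result $\Gamma_v$.

From now on, $d_0$ and $d_1$ denote the distances to the set of vertices and to the union of the edges. Set $\ell=|\log t|$. For a face $S$, put $S_t=\{x+tH\nu:x\in S\}$. This family satisfies $V-H=O(t)$. *Rescaled* statements at time $t$ refer to the length unit $\sqrt t$ and the time unit $t$.

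**Lemma 6.1.** *For small $t>0$ there is a moving partition, with interface $\widehat\Sigma_t$, that satisfies Herring's condition and has the following properties.*

1. *It equals $v+\sqrt t\,\Gamma_v$ where $d_0\le\frac12\ell^2\sqrt t$, and it has no quadruple points elsewhere. It equals the union of the $S_t$ where $d_1\ge3\ell^2\sqrt t$.*
2. *Consider a point with $d_0\ge\frac14\ell^2\sqrt t$. On balls of fixed radius about it, the rescaled flow is $O(\sqrt t\,\ell^C)$-close in each space–time $C^k$ norm to an exact solution. If $d_1\le3\ell\sqrt t$, this solution is the expanding cylinder over $\gamma_{e,y}$, where $e(y)$ is the nearest edge point. Otherwise it is a static plane.*
3. *For all $L,\epsilon>0$ there is $\sigma>0$ with the following property. Rescale the flow by $\sigma\sqrt t$ about any of its points. In $B_{10L}\times[-10,10]$ it is then the image of a rigidly moved model cone under a map $X_0$ with $\|X_0-\mathrm{id}\|_{\mathcal X}\le\epsilon$.*

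*Proof.* In the region $d_0\ge\frac14\ell^2\sqrt t$, the tubes $d_1\le3\ell\sqrt t$ around different edges are disjoint. In this region use

$$
\bigcup_y\bigl(e(y)+\sqrt t\,\gamma_{e,y}\bigr)\quad\text{where }d_1\le\ell\sqrt t,
$$

and use $S_t$ where $d_1\ge2\ell\sqrt t$. In between, both are normal graphs over $S$. Interpolate their heights with $\chi(d_1/\ell\sqrt t)$. Call the result $\Sigma'_t$.

On rescaled balls of radius $3\ell^2$, the edges and faces differ from their tangent lines and planes by $O(\sqrt t\,\ell^C)$. The expanders $\gamma_{e,y}$ vary by the same order. Their tails at distance $\ell$ are smaller than any power of $t$. Hence $\Sigma'_t$ satisfies property 2.

Consider the annulus $\frac14\ell^2\le d_0/\sqrt t\le3\ell^2$. By Theorem 2.4, $\Sigma'_t$ is there the image of $v+\sqrt t\,\Gamma_v$ under $\mathrm{id}+W'$, where the rescaled size of $W'$ is $O(\sqrt t\,\ell^C)+O(\ell^{-\infty})$.

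The second term need not be bounded by a power of $t$ when $\ell=|\log t|$. We therefore **replace $\ell$, here and in the statement of the lemma, by**

$$
\ell=t^{-\eta_0},\qquad\eta_0>0\text{ small and fixed}.\tag{6.1}
$$

All the preceding estimates remain valid, and now $O(\ell^{-\infty})$ is smaller than any power of $t$. For each $k$, the exponent $C$ does not depend on $\eta_0$. We use property 2 only for $k\le10$, and $\eta_0$ is fixed after (6.2).

Join the two pieces by using the displacement $\bigl(1-\chi(d_0/\ell^2\sqrt t)\bigr)W'$.

The angles along the triple lines now differ from $120^\circ$ by $O(\sqrt t\,\ell^C)$ in rescaled $C^k$. They are exact for $d_0\le\ell^2\sqrt t$. Let $s$ be the distance to the triple line within a sheet. Replacing sheet $a$ by the normal graph of $\tan(\beta_a)\,s\,\chi(s/c\sqrt t)$ turns it through the angle $\beta_a$ about the line. Choose the unique small $\beta_a$ with sum zero that restore Herring's condition. This defines $\widehat\Sigma_t$ and proves properties 1 and 2.

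Away from the quadruple points, the rescaled flows have uniformly bounded geometry up to the order just fixed, and this gives property 3. Near a quadruple point, take the chart $\Phi$ of (F2). On each sheet, replace its tangential part by the Whitney regularization of Proposition 4.2, and lift the result to the sheet as a graph. Interior estimates show that the new chart belongs to $\mathcal X$. Its differential at the vertex is unchanged. Rescalings of $\sqrt t\,\Phi$ give property 3. ∎

Use the norms of Section 4.1 on the rescaled flow, computed in these charts. Different choices of charts give uniformly equivalent norms. Under rescaling, $W$ is divided by $\sqrt t$, $f$ is multiplied by $\sqrt t$, and $b$ is unchanged.

Cover the rescaled torus by unit balls with bounded overlap. Let $[W]_t$ be the square root of the sum of the squared $\mathcal X$-norms over these balls, on the time interval corresponding to $[t/2,t]$. Set

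$$
\|W\|_{\mathcal X^\beta}=\sup_{0<t\le T}t^{-\beta}[W]_t,
$$

and define $\mathcal Y^\beta$ in the same way.

Let $\mathcal D=V-H$ be the defect of $\widehat\Sigma_t$. It vanishes near the quadruple points. Its rescaled size is $O(\sqrt t\,\ell^C)$ on $O(t^{-1/2}\ell^4)$ balls, and $O(t^{3/2})$ on the remaining $O(t^{-1})$ balls that meet the flow. Thus

$$
[(\mathcal D,0)]_t\le Ct^{1/4}\ell^{C}.\tag{6.2}
$$

Fix $\eta_0$ in (6.1) so small that $\ell^C\le t^{-1/100}$ for all exponents $C$ used above. Put $\delta=1/5$. Then $\|(\mathcal D,0)\|_{\mathcal Y^\delta}\to0$ as $T\downarrow0$.

## 7. Schwarz construction

Let $\mathcal M(W)$ be the quantity $V-H$ of the flow $(\mathrm{id}+W)(\widehat\Sigma_t)$, and let $\mathcal B(W)=\sum_a\nu_a$ be its Herring defect. Both are pulled back to $\widehat\Sigma_t$. In a chart, with $X=X_0+W$,

$$
\mathcal M(W)=\nu[X]\cdot\bigl(\partial_tX-g^{bc}[X]\,\partial_{bc}X\bigr).
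$$

The coefficients are smooth functions of $\nabla X$, and $C^\alpha$ functions are multipliers on $\mathcal F$. Hence $\mathcal M$ and $\mathcal B$ are smooth maps in the local rescaled norms, with uniform bounds for small $W$.

For $\lambda\ge0$ define

$$
\mathcal L_\lambda W=\bigl(\mathcal Ju+\lambda u/t,\ \mathcal Ku\bigr),\qquad u=W\cdot\nu.
$$

By (3.1), $\mathcal L_0$ differs from $D(\mathcal M,\mathcal B)(0)$ by $(W^\top\!\cdot\nabla\mathcal D,0)$. This term has operator norm $O(T^{1/4})$. In particular, $\mathcal L_\lambda:\mathcal X^\beta\to\mathcal Y^\beta$ is bounded.

### 7.1. The overlapping space–time operator

**Proposition 7.1.** *There is $\lambda_0>0$ such that, for small $T$, the operator $\mathcal L_{\lambda_0}:\mathcal X^\delta\to\mathcal Y^\delta$ has a right inverse $\mathcal S_*$ bounded independently of $T$.*

*Proof.* Since $\mathcal L_\lambda W=t^{-\lambda}\mathcal L_0(t^\lambda W)$, it suffices to treat $\mathcal L_0:\mathcal X^K\to\mathcal Y^K$ for one large $K$.

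Take $L$ large, $\epsilon$ small, and $\sigma$ from Lemma 6.1(3). Put $t_m=(1+\sigma^2)^mT$. For $m\le0$, choose the following cutoffs.

- A partition of unity $\omega_m(t)$ on $(0,T]$, with $\omega_m$ supported in $(t_{m-1},t_{m+1})$.
- Functions $\widetilde\omega_m(t)$ that equal one for $t\le t_{m+2}$ and zero for $t\ge t_{m+3}$.
- Functions $\zeta_{mk}(x)$ with $\sum_k\zeta_{mk}^2=1$, supported in balls of radius $L\sigma\sqrt{t_m}$ with bounded overlap.

In this proof, $[\,\cdot\,]_m$ denotes the square-summed norm over these balls on $[t_{m-2},t_m]$, with length unit $\sigma\sqrt{t_m}$. It gives equivalent norms on $\mathcal X^K$ and $\mathcal Y^K$, with constants independent of $T$. In this unit, the derivatives of $\zeta_{mk}$ are $O(1/L)$.

Given $\mathbf f=(f,b)$, transfer $\omega_m\zeta_{mk}\mathbf f$ to the model cone of its patch. Apply the projection (8.1) of that cone to the junction datum, so that it lies in the space $\mathcal G$ of the cone. This changes the datum by a relative error $O(\epsilon)$. Let $W_{mk}$ be the solution from Proposition 4.2, and set

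$$
\mathcal S\mathbf f=\sum_{m,k}\widetilde\omega_m\zeta_{mk}W_{mk}.
$$

Then $\mathcal L_0\mathcal S\mathbf f=\mathbf f+\mathcal R_1\mathbf f+\mathcal R_2\mathbf f$, where

$$
\mathcal R_2\mathbf f=\sum_{m,k}\bigl(\widetilde\omega_m'\zeta_{mk}W_{mk}\cdot\nu,\ 0\bigr).
$$

The term $\mathcal R_1$ contains the errors of the model approximation, which are $O(\epsilon)$, and the commutators with $\zeta_{mk}$, which are $O(1/L)$.

The model solutions are causal. Moreover, $\widetilde\omega_m'$ is supported at least one time step after $\omega_m$. Therefore

$$
[\mathcal R_1\mathbf f]_j\le C(\epsilon+L^{-1})\sup_{m\le j}[\mathbf f]_m,\qquad
[\mathcal R_2\mathbf f]_j\le C\sup_{m\le j-1}[\mathbf f]_m,
$$

with $C$ independent of $L,\epsilon,\sigma$. On $\mathcal Y^K$ this gives

$$
\|\mathcal R_1+\mathcal R_2\|\le C(\epsilon+L^{-1})+C(1+\sigma^2)^{-K}.
$$

Choose $L$ and $\epsilon$, and then $K$, so that the right-hand side is at most $\frac12$. A right inverse is $\mathcal S(I+\mathcal R_1+\mathcal R_2)^{-1}$. ∎

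### 7.2. A weighted energy estimate

**Proposition 7.2.** *For small $T$, all $\lambda\ge0$, and all $W\in\mathcal X^\delta$, the function $u=W\cdot\nu$ satisfies*

$$
\|u(t)\|_{L^2(\widehat\Sigma_t)}\le Ct^{1+\delta}\|\mathcal L_\lambda W\|_{\mathcal Y^\delta}.\tag{7.1}
$$

*Proof.* For a large constant $M$, consider the bounded weight

$$
\varphi=\min\Bigl\{\frac{d_0^2}{4t},\ \frac{d_1^2}{4t}+M^4,\ M^2+M^4\Bigr\}.
$$

Put $z=e^{\varphi/2}u$ and $U=-\frac12D_t\varphi-\frac14|\nabla\varphi|^2$, and write $\mathcal L_\lambda W=(f,b)$. The transport formula and (3.2) give

$$
\frac12\frac d{dt}\|z\|_2^2+\mathcal Q(z)+\int\Bigl(U+\frac\lambda t\Bigr)z^2
=\int e^{\varphi/2}fz+\frac23\int_Je^{\varphi/2}\sum_a(b\cdot n_a)z_a.\tag{7.2}
$$

To justify this at a quadruple point, remove a ball of radius $s$ that moves with the point. By (3.3), $|\nabla u|=O(s^{\alpha-1})$ on its boundary, so the additional terms vanish as $s\to0$.

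We claim that, for large $M$ and small $t$,

$$
\mathcal Q(z)+\int Uz^2\ge c\|\nabla z\|_2^2-\frac9{8t}\|z\|_2^2.\tag{7.3}
$$

Work in rescaled variables. Let $o(1)$ denote quantities that tend to zero when first $t\to0$ and then $M\to\infty$. Almost everywhere, $U$ can be computed from a term that attains the minimum in $\varphi$.

- The first term attains it throughout $d_0\le2M^2$, and only where $d_0\le3M^2$. There the flow is the exact expander, and $U=\frac1{16}|x^\top|^2$, with $x$ measured from the vertex.
- The second term attains it only where $d_0\ge2M^2$ and $d_1\le2M$. By Theorem 2.4 and Lemma 6.1, $U=\frac1{16}|x'^\top|^2+o(1)$ there, with $x'$ measured from the nearest edge point.
- The third term attains it only where $d_1\ge2M$. There $U=0$.

In particular, $U\ge-o(1)$ everywhere.

Choose cutoffs with $\sum\chi_\iota^2=1$ and $\sum|\nabla\chi_\iota|^2\le CM^{-2}$, each of one of the three types below. Then

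$$
\mathcal Q(z)=\sum_\iota\mathcal Q(\chi_\iota z)-\int\sum_\iota|\nabla\chi_\iota|^2z^2.
$$

We bound $\mathcal Q(z_\iota)+\int Uz_\iota^2$ from below for $z_\iota=\chi_\iota z$.

*Vertex cutoffs* are supported in $d_0\le2M^2$. Lemma 3.1 with $n=2$ gives the lower bound $-\|z_\iota\|_2^2$.

*Edge cutoffs* are supported in subsets of $\{d_0\ge M^2,\ d_1\le2M\}$ of diameter $O(M)$. There the flow is close to an expanding cylinder. As $t\to0$, the error is smaller than any power of $1/M$. On the cylinder $|x^\top|^2=|x'^\top|^2+y^2$, so $U\ge\frac1{16}|x'^\top|^2-o(1)$. Apply Lemma 3.1 with $n=1$ on each cross-section. This gives the lower bound $-\frac34\|z_\iota\|_2^2-o(1)\|z_\iota\|_{H^1}^2$.

*Face cutoffs* are supported in $\{d_0\ge M^2,\ d_1\ge M\}$. This set contains no triple lines, and $|A|+|V|=o(1)$ on it. The lower bound is $-o(1)\|z_\iota\|_2^2$.

Summing gives

$$
\mathcal Q(z)+\int Uz^2\ge-\|z\|_2^2-o(1)\|z\|_{H^1}^2.
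$$

By the remark following (3.3), the same expression is also at least $\frac12\|\nabla z\|_2^2-C\|z\|_2^2$, with $C$ independent of $M$. A convex combination of the two bounds proves (7.3). Fix $M$ accordingly.

Return to the original variables, and let $\mathsf n=\|(f,b)\|_{\mathcal Y^\delta}$. By (4.2) and the Cauchy–Schwarz inequality over the patches, the right-hand side of (7.2) is at most

$$
C\,\mathsf n\,t^{1/2+\delta}\bigl(\|\nabla z\|_2+t^{-1/2}\|z\|_2\bigr).
$$

Young's inequality gives

$$
\frac d{dt}\|z\|_2^2\le\frac7{3t}\|z\|_2^2+C\mathsf n^2t^{1+2\delta}.
$$

Since $W\in\mathcal X^\delta$, we have $\|z\|_2^2=O(t^{2+2\delta})$, and $2+2\delta=12/5>7/3$. Multiply by $t^{-7/3}$ and integrate from zero to obtain (7.1). ∎

### 7.3. Removal of the damping

**Proposition 7.3.** *There is $C_1$, independent of small $T$, such that every $\mathbf f\in\mathcal Y^\delta$ equals $\mathcal L_0W$ for some $W$ with $\|W\|_{\mathcal X^\delta}\le C_1\|\mathbf f\|_{\mathcal Y^\delta}$.*

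*Proof.* Suppose that $\mathcal L_\lambda$ is onto for some $\lambda\in[0,\lambda_0]$. Let $\mathcal L_\lambda W'=\mathbf f$ and $u=W'\cdot\nu$. Put

$$
W=\mathcal S_*\bigl(\mathbf f+((\lambda_0-\lambda)u/t,\,0)\bigr).
$$

Then $\mathcal L_{\lambda_0}(W-W')=0$, so $W\cdot\nu=u$ by (7.1). Hence $\mathcal L_\lambda W=\mathbf f$.

On each rescaled patch, the $\mathcal X$-norm of $W$ controls $\|u\|_{C^\alpha}$. It also controls $\rho$ times the parabolic Lipschitz constant of $u$ on $Q_{\rho/2}$. Interpolation therefore gives, for every $\eta>0$,

$$
\|(u/t,0)\|_{\mathcal Y^\delta}\le\eta\|W\|_{\mathcal X^\delta}+C_\eta\sup_tt^{-1-\delta}\|u(t)\|_2.
$$

Use (7.1) and absorb the first term. This yields $\|W\|_{\mathcal X^\delta}\le C_1\|\mathbf f\|_{\mathcal Y^\delta}$, with $C_1$ independent of $\lambda$ and $T$.

By successive approximation, $\mathcal L_{\lambda'}$ is then onto whenever $|\lambda'-\lambda|\le c/C_1$. Starting from $\lambda_0$, we reach zero in finitely many steps. ∎

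## 8. The nonlinear problem and recovery

The Herring defect $\mathcal B(W)$ is normal to the displaced triple lines, so it need not lie in $\mathcal G$. Let $P$ be the orthogonal projection onto the normal planes of the undisplaced lines. For a $C^\alpha$ field $b$ along $J$, define near a quadruple point $p$

$$
\Pi b=P\bigl(b-\tfrac38\zeta\,\mathbf m\bigr),\qquad\mathbf m=\sum_{\text{four lines}}Pb(p).\tag{8.1}
$$

Here $\zeta$ is a cutoff of small fixed rescaled radius that equals one at $p$. Elsewhere put $\Pi b=Pb$. The four projections at $p$ add up to $\frac83I$, so $\Pi$ is a bounded projection onto $\mathcal G$.

*Proof of Theorem 2.3.* Edge resolutions exist by Lemma 3.2. Fix one, and set $\mathcal N(W)=(\mathcal M(W),\Pi\mathcal B(W))$.

*Solving the equation.* By (6.2), $\|\mathcal N(0)\|_{\mathcal Y^\delta}\to0$ as $T\downarrow0$. On the unit ball of $\mathcal X^\delta$, every local rescaled norm of $W$ is at most $CT^\delta$. The uniform smoothness of $\mathcal N$ gives

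$$
\|D\mathcal N(W)-\mathcal L_0\|_{\mathcal X^\delta\to\mathcal Y^\delta}\le CT^\delta.
$$

Start with $W_0=0$, and use Proposition 7.3 to solve

$$
\mathcal L_0(W_{j+1}-W_j)=-\mathcal N(W_j),\qquad\|W_{j+1}-W_j\|\le C_1\|\mathcal N(W_j)\|.
$$

For small $T$, the iterates stay in the unit ball and $\|\mathcal N(W_{j+1})\|\le\frac12\|\mathcal N(W_j)\|$. They converge to a field $W$ with $\mathcal N(W)=0$ and

$$
t^{-1/2}|W|+|\nabla W|\le Ct^\delta.\tag{8.2}
$$

*Recovery of Herring's condition.* Since $\mathcal B$ is normal to the displaced line, $|(I-P)\mathcal B|\le Ct^\delta|\mathcal B|$. At a quadruple point, the four values of $\mathcal B$ add up to zero. Hence $|\mathbf m|\le Ct^\delta\max|\mathcal B|$ there.

The equation $\Pi\mathcal B=0$ gives $|P\mathcal B|\le|\mathbf m|$ at that point. For small $t$, these inequalities force $\mathcal B=0$ at the point, and so $\mathbf m=0$. Then $P\mathcal B=0$ on all of $J$, and therefore $\mathcal B=0$.

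*Recovery of the partition.* By Lemma 6.1(3), intrinsic and ambient distances on $\widehat\Sigma_t$ are comparable below the scale $c\sqrt t$. Together with (8.2), this shows that $W(\cdot,t)$ has Lipschitz constant $O(t^\delta)$ for the ambient distance. Extend it to $\mathbb T^3$ with comparable Lipschitz and uniform bounds.

Then $\mathrm{id}+W(\cdot,t)$ is a bi-Lipschitz homeomorphism. Let $\Omega_i(t)$ and $\Sigma_t$ be the images of the approximate phases and interface. The open sheets solve $V=H$ classically, so they are smooth. Lemma 4.3, applied at small scales, gives smoothness up to the triple lines. Thus we have a regular solution.

*Initial behavior.* By construction and (8.2), the Hausdorff distance from $\Sigma_t$ to $\Sigma_0$ is $O(\sqrt t)$. The phases agree with the initial ones outside an $O(\sqrt t)$-neighborhood of $\Sigma_0$. Away from the edges, (8.2) gives $C^1$ convergence.

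For $\sqrt t\le\eta$, the part of $\Sigma_t$ in $\{d_1\le\eta\}$ is covered by $O(\eta/t)$ patches, each of area $O(t)$. Its area is therefore $O(\eta)$, and the total area converges. This proves assertion 1. Assertion 2 follows from Lemma 6.1 and (8.2). ∎
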